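\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remsthm}[thm]{Remarks on Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Quantitative Minkowski inequalities]{Quantitative Minkowski inequalities\\ for arbitrary domains in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the stability problem for Minkowski's inequality between total mean curvature and area for all bounded smooth domains in $\R^3$. No assumption is made on curvature, genus, or closeness to a ball, and all constants are universal. The deficit $\delta$ controls the squares of the Fraenkel asymmetry and of the oscillation of the normal, and these exponents are optimal. Moreover, a connected boundary lies in a spherical shell of relative width at most $\sqrt{2\delta\log(1/\delta)}+C\sqrt\delta$, where both the logarithm and the constant $2$ are optimal. This is a three-dimensional version of Bonnesen's annulus theorem for non-convex sets. The main step is to bound the isoperimetric deficit by the Minkowski deficit. To this end, we show that Steiner's formula survives as an inequality for every connected domain.
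\end{abstract}

\maketitle

\section{Introduction and main results}

Once the equality cases of a geometric inequality are known, one would like to measure by how much the inequality improves away from them. The model result is due to Bonnesen \cite{Bo24}: a closed convex curve in the plane lies in an annulus whose squared width is bounded by the isoperimetric deficit. In space, the isoperimetric deficit controls the square of the Fraenkel asymmetry by Fusco, Maggi, and Pratelli \cite{FMP08} and the square of the $L^2$-oscillation of the normal by Fusco and Julin \cite{FJ14}. However, it does not detect thin spikes. Uniform estimates in the spirit of Bonnesen therefore need additional hypotheses, such as the convexity or near sphericity in the work of Fuglede \cite{Fu89}.

Next to the isoperimetric inequality stands Minkowski's inequality \cite{Mi03}. By a \emph{domain} we mean a nonempty bounded open set $\Omega\subset\R^3$ with smooth boundary $\Sigma$; it need not be connected. Let $\nu$ be the outer unit normal and $H$ the sum of the principal curvatures, so that $H=2$ on the unit sphere. We define the radius and the \emph{Minkowski deficit} of $\Omega$ as
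\begin{equation*}
r(\Omega)\coloneqq\frac1{8\pi}\int_\Sigma|H|\dd A\qquad\text{and}\qquad\delta(\Omega)\coloneqq1-\frac{|\Sigma|}{4\pi r(\Omega)^2}\,,
\end{equation*}
where $|\Sigma|$ is the area. Minkowski proved that
\begin{equation}\label{eq:mink}
\delta(\Omega)\geq0
\end{equation}
for convex $\Omega$. This was extended to star-shaped mean convex domains by Guan and Li \cite{GL09} and to outward minimizing domains by Huisken; see \cite{FS14,AFM22}. The problem for general domains is discussed in \cite{DHMT16}, and the absolute value cannot be omitted even near the sphere \cite{CEK23}. Very recently, J.~Li and X.~Li treated mean convex spheres by means of a signed support function \cite{LL26a}, and more general surfaces by means of a component function and an obstacle problem \cite{LL26b}.

Less is known about the stability of \eqref{eq:mink}. For convex bodies there are the estimates of Groemer and Schneider \cite{GS91}; see also \cite[Section~7.6]{Sc14}. Beyond convexity, quantitative inequalities of Minkowski type were obtained for nearly spherical sets by Glaudo \cite{Gl22} and by VanBlargan and Wang \cite{VW24}, and for star-shaped sets, with curvature-dependent constants, by Scheuer \cite{Sc21}. To our knowledge, it has remained open whether the deficit alone controls the distance to a ball at the optimal rate, even for mean convex domains. Our first main result answers this question for all domains.

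For $y\in\R^3$ and $r=r(\Omega)$, the Fraenkel asymmetry and the oscillation of the normal with respect to $y$ are
\[
A_F(\Omega,y)\coloneqq\frac{|\Omega\,\Delta\,B_r(y)|}{r^3}\,,\qquad
A_\nu(\Omega,y)\coloneqq\frac1r\left(\int_\Sigma\Big|\nu(x)-\frac{x-y}{|x-y|}\Big|^2\dd A(x)\right)^{\frac12}.
\]
Throughout, $c$ and $C$ denote positive universal constants, whose values may change from line to line.

\begin{thm}[Stability for Minkowski's inequality]\label{thm:L1}
For every domain $\Omega\subset\R^3$ there is a point $y\in\R^3$ such that
\[
A_F(\Omega,y)^2+A_\nu(\Omega,y)^2\leq C\delta(\Omega)\,.
\]
Neither exponent $2$ can be lowered.
\end{thm}

Our second main result is a uniform estimate. We denote the relative width of the thinnest spherical shell around $\Sigma$ by
\[
W(\Omega)\coloneqq\frac1{r(\Omega)}\inf_{y\in\R^3}\Big(\max_{x\in\Sigma}|x-y|-\min_{x\in\Sigma}|x-y|\Big)\,.
\]

\begin{thm}[Bonnesen-type stability]\label{thm:shell}
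Every domain $\Omega\subset\R^3$ with connected boundary and deficit $\delta=\delta(\Omega)$ satisfies
\[
W(\Omega)\leq\sqrt{2\delta\log(1/\delta)}+C\sqrt\delta\,.
\]
The constant $2$ cannot be lowered.
\end{thm}

\addtocounter{thm}{-1}
\begin{remsthm}
(i) For $\delta=0$ the right side is read as $0$. For small $\delta$ the proof shows that the inner ball of the shell lies in $\Omega$. Hence the theorem bounds the Hausdorff distance between $\Sigma$ and a round sphere.

(ii) The examples that show optimality are convex. To leading order, surfaces of arbitrary genus with sign-changing mean curvature are thus exactly as stable as convex ones.

(iii) Connectedness is necessary, as one sees by adding a tiny distant ball or by removing a tiny ball at the center.

(iv) The theorem has no analogue for the total mean curvature in $\R^N$, $N\geq4$. There a spike of unit length and radius $\varepsilon$ contributes only $O(\varepsilon^{N-3})$ to $\int|H|\dd A$.
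\end{remsthm}

The difficulty in both theorems lies in the part of $\Sigma$ inside the convex hull. It may contain minimal pieces of complicated topology, which carry area but no mean curvature. We control them by showing that the volume cannot be small.

\begin{prp}[Relation between the deficits]\label{prp:deficits}
Every domain $\Omega\subset\R^3$ satisfies
\[
|\Omega|\geq\frac{4\pi}3r(\Omega)^3\,(1-C\delta(\Omega))\,.
\]
In particular, its isoperimetric deficit obeys $1-6\sqrt\pi\,|\Omega|\,|\Sigma|^{-3/2}\leq C\delta(\Omega)$.
\end{prp}

The lower bound on the volume comes from an upper bound for the parallel sets $\Omega_\rho\coloneqq\{p\in\R^3\mid\dist(p,\Omega)<\rho\}$. We write $t_\pm=\max\{\pm t,0\}$.

\begin{thm}[Steiner inequality]\label{thm:steiner}
Every connected domain $\Omega\subset\R^3$ satisfies, for all $\rho>0$,
\[
|\Omega_\rho|\leq|\Omega|+\rho\,|\Sigma|+\frac{\rho^2}2\int_\Sigma H_+\dd A+\frac{4\pi}3\rho^3\,.
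\]
\end{thm}

Equality holds for convex domains. Note that neither the Gauss curvature nor the genus appears. The planar counterpart is the classical inequality for parallel curves of Sz.-Nagy \cite{SN59} and Hartman \cite{Ha64}.

We claim no novelty for \eqref{eq:mink} itself. A component function and an obstacle problem are also the tools of \cite{LL26b}, and we credit this strategy to that work. Since we need a component function for balls and a version of \eqref{eq:mink} with remainder terms, we prove everything directly, including \eqref{eq:mink} in the generality used here.

\subsection{Structure of the paper}
Section \ref{sec:prel} collects facts on surfaces and on functions on the sphere. In Section \ref{sec:comp} we count the components of the intersections of $\overline\Omega$ with balls. This yields Theorem \ref{thm:steiner} and a weighted bound for the mean width. In Section \ref{sec:hull} we combine the latter with an obstacle problem to control the convex hull and then the volume. Section \ref{sec:shell} passes from the convex hull to the surface, completes the proofs, and gives the examples.

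\subsection{Sharpness of the results and open problems}
The exponents in Theorem \ref{thm:L1} and the leading term in Theorem \ref{thm:shell} are sharp. We do not determine the best constants in Theorem \ref{thm:L1} and Proposition \ref{prp:deficits}. Embeddedness enters through the enclosed volume, and we do not know whether Theorem \ref{thm:shell} holds for immersed surfaces.

\section{Preliminaries}\label{sec:prel}

\subsection{Surfaces and convex hulls}
The tangential part $x^\top$ of the position vector has divergence $2-H\,x\cdot\nu$ on $\Sigma$. Integrating this for all choices of the origin gives
\begin{equation}\label{eq:virial}
\int_\Sigma H\,x\cdot\nu\dd A=2|\Sigma|\qquad\text{and}\qquad\int_\Sigma H\nu\dd A=0\,.
\end{equation}
By the Michael--Simon inequality \cite{MS73}, there is a universal $c_0\in(0,1]$ such that every compact smooth surface $D\subset\R^3$ with boundary satisfies
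\begin{equation}\label{eq:MS}
c_0|D|^{\frac12}\leq\mathcal H^1(\partial D)+\int_D|H|\dd A\,.
\end{equation}

We write $h(u)\coloneqq\max_{x\in\Sigma}x\cdot u$ for the support function of the convex hull of $\Omega$. Its restriction to $\Sp$ is Lipschitz, and
\begin{equation}\label{eq:contact}
x(u)\coloneqq h(u)u+\nabla h(u)\in\Sigma
\end{equation}
at every point $u\in\Sp$ of differentiability.

\subsection{A Lorentzian quadratic form on the sphere}
Let $\sigma$ be the uniform probability measure on $\Sp$, and put
\[
\bar f\coloneqq\int f\dd\sigma\,,\qquad L\coloneqq1+\tfrac12\Delta\,.
\]
Support functions satisfy $Lh\geq0$ in the sense of distributions. If $\Omega$ is convex with positive curvature, then $r(\Omega)=\bar h$ and $|\Sigma|=4\pi\int hLh\dd\sigma$; see \cite{Sc14}.

Let $f^{(l)}$ be the component of $f$ in the spherical harmonics of degree $l$. The form $\int fLf\dd\sigma$ has exactly one positive direction. More precisely,
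\[
\|f\|^2\coloneqq\bar f^{\,2}-\int\big(f^2-\tfrac12|\nabla f|^2\big)\dd\sigma=\sum_{l\geq2}\Big(\frac{l(l+1)}2-1\Big)\int(f^{(l)})^2\dd\sigma
\]
defines a Hilbert seminorm on $H^1(\Sp)$, with associated product $\langle f,g\rangle=\bar f\bar g-\int fLg\dd\sigma$. We have
\begin{equation}\label{eq:norms}
\|f\|^2\leq\frac12\int|\nabla f|^2\dd\sigma\,,\qquad\text{and}\qquad\int|\nabla f|^2\dd\sigma\leq3\|f\|^2\quad\text{if }f^{(1)}=0\,.
\end{equation}
If $f\in H^1(\Sp)$ and $Lf$ is bounded, then $f\in W^{2,p}(\Sp)$ for all $p<\infty$, and so $f\in C^1(\Sp)$. We need two pointwise estimates for such functions. The kernel in the first one goes back to Christoffel's problem; see \cite{Be69}.

\begin{lem}\label{lem:green}
Let $f\in H^1(\Sp)$ with $f^{(1)}=0$ and $Lf$ bounded.
\begin{enumerate}
\item[(i)] If $Lf\geq0$, then $f\leq2\bar f$.
\item[(ii)] If $0\leq Lf\leq4$ and $\|f\|^2\leq\delta$ for some $\delta\in(0,1)$, then
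\[
\osc f\leq\sqrt{2\delta\log(1/\delta)}+C\sqrt\delta\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix $u\in\Sp$ and write $t=u\cdot v$ for $v\in\Sp$. We identify functions with measures by means of $\sigma$ and denote the unit point mass at $u$ by $\mathbf d_u$. Direct computation gives
\[
\Delta\log(1-t)=\mathbf d_u-1\qquad\text{and}\qquad L\big(2+2t\log(1-t)\big)=\mathbf d_u-3t\,.
\]
The second identity shows that $f(u)=\int(2+2t\log(1-t))Lf\dd\sigma$. Since $t\log(1-t)\leq0$, this proves (i).

For (ii) we subtract the mean, so that $\bar f=0$, $|Lf|\leq4$, and $\int f^2\dd\sigma\leq\delta$. Put $g_u\coloneqq\log\max\{1-t,\sqrt\delta\}$. This function differs from $\log(1-t)$ by $\sqrt\delta/2$ in $L^1(\sigma)$. The first identity and $\Delta f=2Lf-2f$ therefore give
\[
f(u)=2\int g_uLf\dd\sigma+O(\sqrt\delta)=-2\langle g_u,f\rangle+O(\sqrt\delta)\,.
\]
We have
\[
\int|\nabla g_u|^2\dd\sigma=\frac12\int_{-1}^{1-\sqrt\delta}\frac{1+t}{1-t}\dd t\leq\log\frac2{\sqrt\delta}\,.
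\]
For a second point $u'$, the distribution $\lambda=\Delta g_{u'}+1$ is a probability measure. Since $g_u\leq\log2$ and $\bar g_u\geq\log2-1$, we find
\[
\int\nabla g_u\cdot\nabla g_{u'}\dd\sigma=\bar g_u-\int g_u\dd\lambda\geq-1\,.
\]
By \eqref{eq:norms} it follows that $\|g_u-g_{u'}\|^2\leq\frac12\log(1/\delta)+2$. The Cauchy--Schwarz inequality now bounds $f(u)-f(u')$ as claimed.
\end{proof}

\section{The component function and the Steiner inequality}\label{sec:comp}

In this section $\Omega$ is connected. Besides Theorem \ref{thm:steiner}, we prove the following estimate.

\begin{prp}[Weighted mean width bound]\label{prp:width}
Let $\Omega$ be a connected domain. If $\eta\in W^{2,2}(\Sp)$ satisfies $\eta\geq0$ and $L\eta\geq0$, then
\[
\int hL\eta\dd\sigma\leq\frac1{8\pi}\int_\Sigma\eta(\nu)H_+\dd A\,.
\]
\end{prp}

Both statements pass to $C^2$-limits of $\Sigma$. By approximating a defining function of $\Omega$ by polynomials on a large ball, we may thus assume throughout this section that $\Omega$ is semialgebraic. We use the basic properties of semialgebraic sets, namely stratification, Sard's theorem, semialgebraic choice, and the uniform bound on the number of components in a family; see \cite{BCR98}.

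\subsection{Critical points and the component function}
A point $x\in\Sigma$ is \emph{critical} for $p\in\R^3$ if
\[
p=N(x,s)\coloneqq x+s\nu(x)
\]
for some $s\in\R$. We then call $|s|$ a \emph{critical distance} of $p$. Every $p$ has only finitely many critical distances. At a critical point, the Hessian of $\frac12|\cdot-p|^2$ on $\Sigma$ has the eigenvalues $1+s\kappa_1$ and $1+s\kappa_2$, where $\kappa_1,\kappa_2$ are the principal curvatures. Their product $J(x,s)$ is the Jacobian of $N$, and $x$ is \emph{degenerate} if $J(x,s)=0$.

Let $Z$ be the closure of the set of points that lie on $\Sigma$, or have a degenerate critical point, or have two distinct critical points at the same distance. Away from the critical values of $N$, the critical points locally form finitely many smooth branches $x_i(p)$, and their number is uniformly bounded. The distances $d_i=|p-x_i|$ satisfy $\nabla(d_i^2/2)=p-x_i$, so no two of them agree on an open set. Hence $Z$ is semialgebraic of dimension at most $2$.

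Let $b(p,s)$ be the number of connected components of $\overline\Omega\cap\overline B_s(p)$. This function is bounded and equals $1$ for large $s$. It is locally constant near every $(p,s)$ for which $s>0$ is not a critical distance of $p$, because $\partial B_s(p)$ is then transversal to $\Sigma$. For a smooth even function $F$ on $\R$ we define the \emph{component function}
\[
\Gamma_F(p)\coloneqq F(0)-\int_0^\infty(b(p,s)-1)F'(s)\dd s\,.
\]
It is continuous by dominated convergence. If $F$ is nonincreasing on $[0,\infty)$, then
\begin{equation}\label{eq:lower}
\Gamma_F(p)\geq F(\dist(p,\Omega))\,.
\end{equation}

Let $p\notin Z$, write $p=N(x_i,s_i)$, and let $e_i$ be the jump of $b(p,\cdot)$ at $d_i=|s_i|$. We apply Morse theory on the manifold with boundary $\overline\Omega$; see \cite{Br74}. If $s_i<0$, the homotopy type of $\overline\Omega\cap\overline B_s(p)$ does not change at $s=d_i$. If $s_i>0$, a cell is attached whose dimension is the index of $x_i$ on $\Sigma$. In this case $e_i=1$ for index $0$, $e_i\in\{0,-1\}$ for index $1$, and $e_i=0$ for index $2$. Thus
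\begin{equation}\label{eq:sign}
e_i\neq0\quad\text{implies}\quad s_i>0\ \text{ and }\ e_i=\operatorname{sign}J(x_i,s_i)\,.
\end{equation}
The $e_i$ are locally constant off $Z$, and there
\begin{equation}\label{eq:sum}
\Gamma_F=F(0)1_\Omega+\sum_ie_iF(d_i)\,,\qquad1_\Omega+\sum_ie_i=1\,.
\end{equation}
In particular, $\Gamma_F$ is smooth off $Z$, with gradient bounded on bounded sets. Being continuous, it is locally Lipschitz on $\R^3$.

\begin{lem}\label{lem:dim}
Let $Y$ be the set of points that have two distinct critical points at the same distance, at least one of them degenerate. Then $\dim Y\leq1$.
\end{lem}

\begin{proof}
Otherwise $Y$ contains a smooth surface $Y'$ on which such critical points $x\neq x'$, with $x$ degenerate, can be chosen to depend smoothly on $p$. Differentiating $|p-x|^2=|p-x'|^2$ gives $(p-x)\cdot v=(p-x')\cdot v$ for all $v\in T_pY'$.

Since $p=N(x,s)$ on $Y'$, the plane $T_pY'$ lies in the range of $\mathrm dN$. This range has dimension at most $2$ and contains $\nu(x)$. Hence $v=p-x$ belongs to $T_pY'$, and $|p-x|^2=(p-x')\cdot(p-x)$. As both vectors have the same length, this forces $x=x'$, a contradiction.
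\end{proof}

\subsection{A differential inequality}
We write $\hat F(s)\coloneqq F''(s)+2F'(s)/s$ for the radial Laplacian.

\begin{lem}\label{lem:key}
Let $F$ be smooth, even, and nonincreasing on $[0,\infty)$. Then every nonnegative $\psi\in C_c^\infty(\R^3)$ satisfies
\begin{align*}
\int_{\R^3}\Gamma_F\Delta\psi\dd p&\leq\int_{\R^3}\big(\Gamma_{\hat F}-\hat F(0)1_\Omega\big)\psi\dd p\\
&\quad+\int_\Sigma\int_0^\infty\psi(x+s\nu)\frac{|F'(s)|}s(2+sH)_+\dd s\dd A\,.
\end{align*}
\end{lem}

\begin{proof}
\emph{Step 1: The Laplacian off $Z$.} Along a branch with $s_i>0$ we have, with $H$, $\kappa_1$, $\kappa_2$ evaluated at $x_i$ and $J=J(x_i,d_i)$,
\[
\Delta d_i=\frac{\kappa_1}{1+d_i\kappa_1}+\frac{\kappa_2}{1+d_i\kappa_2}=\frac2{d_i}-\frac{2+d_iH}{d_iJ}\,.
\]
Since $|\nabla d_i|=1$, formulas \eqref{eq:sign} and \eqref{eq:sum} give
\[
\Delta\Gamma_F=\Gamma_{\hat F}-\hat F(0)1_\Omega+\sum_{e_i\neq0}\frac{|F'(d_i)|}{d_i}\,\frac{2+d_iH}{|J|}\qquad\text{on }\R^3\setminus Z\,.
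\]
By the area formula for $N$, this function is locally integrable on $\R^3$, and its integral against $\psi$ is at most the right side of the claim. It remains to prove that
\begin{equation}\label{eq:goal}
-\int_{\R^3}\nabla\Gamma_F\cdot\nabla\psi\dd p\leq\int_{\R^3\setminus Z}\psi\,\Delta\Gamma_F\dd p\,.
\end{equation}

\emph{Step 2: The jump across $Z$.} By Lemma \ref{lem:dim} there is a closed semialgebraic set $Z_1\supset Y$ of dimension at most $1$ such that $Z\setminus Z_1$ is a smooth surface. Let $p_0\in Z\setminus Z_1$, and let $n$ be a unit normal of $Z$ at $p_0$. We claim that
\begin{equation}\label{eq:jump}
\limsup_{\varepsilon\downarrow0}\big(\partial_n\Gamma_F(p_0+\varepsilon n)-\partial_n\Gamma_F(p_0-\varepsilon n)\big)\leq0\,.
\end{equation}
Let $t_1,\dots,t_k$ be the positive critical distances of $p_0$. Choose $\tau>0$ so small that the intervals $I_0=[0,\tau]$ and $I_j=[t_j-\tau,t_j+\tau]$ are disjoint. For $p$ near $p_0$ we have $b(p,s)=b(p_0,s)$ outside these intervals. So up to a constant, $\Gamma_F$ is the sum of the functions
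\[
\Gamma^j(p)\coloneqq-\int_{I_j}b(p,s)F'(s)\dd s\,,
\]
and it suffices to check \eqref{eq:jump} for each of them.

Near $p_0$, the function $\Gamma^0$ is constant if $p_0\notin\Sigma$, and it equals $F(\dist(\cdot,\Omega))-F(\tau)$ if $p_0\in\Sigma$. It is of class $C^1$ because $F'(0)=0$. For $j\geq1$ there are only two cases, since $p_0\notin Y$.

Suppose first that $p_0$ has a single critical point $x_0$ at distance $t_j$. For $p\notin Z$ near $p_0$,
\[
\nabla\Gamma^j(p)=\sum_{d_i\in I_j}e_iF'(d_i)\frac{p-x_i}{d_i}\,.
\]
The number of terms is bounded, and the points $x_i$ in this sum tend to $x_0$ as $p\to p_0$. Moreover, the sum of their $e_i$ equals $b(p_0,t_j+\tau)-b(p_0,t_j-\tau)$. Hence $\nabla\Gamma^j$ has a limit at $p_0$, which gives \eqref{eq:jump} for $\Gamma^j$.

Suppose next that all critical points of $p_0$ at distance $t_j$ are nondegenerate. They extend to smooth branches $x_i(p)$, of which only those with $s_i>0$ matter. For $p=p_0$ their descending cells are disjoint and reach the level $t_j-\tau$ without meeting another critical point. This persists for $p$ near $p_0$. Consider the graph whose vertices are the components of $\overline\Omega\cap\overline B_{t_j-\tau}(p)$ and whose edges are the $1$-cells; it does not depend on $p$. For $s\in I_j$ we obtain
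\[
b(p,s)=b(p_0,t_j-\tau)+\#\{i\text{ of index }0\mid d_i\leq s\}-\operatorname{rank}\{i\text{ of index }1\mid d_i\leq s\}\,,
\]
where the rank of a set of edges is the largest size of a forest in it.

For every maximal forest $T$ of the graph, this rank is at least $\#\{i\in T\mid d_i\leq s\}$. Equality holds for all $s$ if $T$ is built greedily in the order of increasing $d_i$, as in \cite{Kr56}. All maximal forests have the same size, so integration yields
\[
\Gamma^j(p)=\text{const}+\sum_{i\text{ of index }0}F(d_i(p))-\max_T\sum_{i\in T}F(d_i(p))\,.
\]
This is a minimum of finitely many smooth functions. It is therefore semiconcave and satisfies \eqref{eq:jump}.

\emph{Step 3: Conclusion.} Assume first that $\psi$ is supported in a small ball around a point of $Z\setminus Z_1$. Integrate by parts outside the $\varepsilon$-neighborhood of $Z$. Up to $O(\varepsilon)$, the boundary term is the integral over $Z$ of $\psi$ times the difference in \eqref{eq:jump}. As $\nabla\Gamma_F$ is bounded there, Fatou's lemma gives \eqref{eq:goal}. By a partition of unity, \eqref{eq:goal} holds whenever $\psi$ vanishes near $Z_1$.

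Finally, within a bounded set, the $\varepsilon$-neighborhood of $Z_1$ has volume $O(\varepsilon^2)$. We can thus cut off a general $\psi$ near $Z_1$ by functions whose gradients tend to $0$ in $L^1$. This proves \eqref{eq:goal} in general.
\end{proof}

\subsection{Proof of Theorem \ref{thm:steiner}}
Let $\zeta\in C_c^\infty(\R)$ be even and nonincreasing on $[0,\infty)$, and set
\[
F(s)\coloneqq\int_{|s|}^\infty\frac1{t^2}\int_0^t\zeta(\tau)\tau^2\dd\tau\dd t\,,\qquad\gamma\coloneqq\int_0^\infty\zeta(t)t^2\dd t\,.
\]
Then $F$ is smooth, $\hat F=-\zeta$, and $F(s)=\gamma/s$ for large $s$. By \eqref{eq:sum} we have $\Gamma_F(p)=\gamma/|p|+O(|p|^{-2})$ at infinity.

Apply Lemma \ref{lem:key} with $\psi=\chi(\cdot/S)$, where $0\leq\chi\leq1$ is a cutoff that equals $1$ near the origin. As $S\to\infty$, the left side tends to $-4\pi\gamma$. By \eqref{eq:lower} we have $\Gamma_{\hat F}=-\Gamma_\zeta\leq-\zeta(\dist(\cdot,\Omega))$, and Fubini's theorem gives
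\[
\int_0^\infty\frac{2|F'(s)|}s\dd s=\int_0^\infty\zeta(t)\dd t\,,\qquad\int_0^\infty|F'(s)|\dd s=\int_0^\infty t\zeta(t)\dd t\,.
\]
Using $(2+sH)_+\leq2+sH_+$, we arrive at
\[
\int_{\R^3}\zeta(\dist(p,\Omega))\dd p\leq\zeta(0)|\Omega|+\int_0^\infty\zeta(t)\Big(|\Sigma|+t\int_\Sigma H_+\dd A+4\pi t^2\Big)\dd t\,.
\]
It remains to let $\zeta$ increase to the indicator function of $(-\rho,\rho)$.
\hfill\qed

\subsection{Proof of Proposition \ref{prp:width}}
By averaging over small rotations we may assume that $\eta$ is smooth. Take $F(s)=-s^2/2$, so that $\Gamma_{\hat F}=-3$, and put $U(p)\coloneqq\Gamma_F(p)+|p|^2/2$. For nonnegative test functions $\psi$ supported outside $\overline\Omega$, Lemma \ref{lem:key} reads
\begin{equation}\label{eq:U}
\int_{\R^3}U\Delta\psi\dd p\leq\int_\Sigma\int_0^\infty\psi(x+s\nu)(2+sH)_+\dd s\dd A\,.
\end{equation}
Outside $\Omega\cup Z$ we have $U=\sum_ie_i(p\cdot x_i-|x_i|^2/2)$ and $\nabla U=\sum_ie_ix_i$. Hence $U$ is Lipschitz and $p\cdot\nabla U-U$ is bounded. Moreover, $U(p)\geq\max_{x\in\Sigma}(p\cdot x-|x|^2/2)$ by \eqref{eq:lower}.

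Along a sequence $S\to\infty$, the functions $U(S\,\cdot)/S$ therefore converge locally uniformly to a positively $1$-homogeneous function $G\geq h$. Rescaling \eqref{eq:U} gives
\[
\int_{\R^3}G\Delta\psi\dd p\leq\int_\Sigma\int_0^\infty\psi(s\nu)\,sH_+\dd s\dd A
\]
for all nonnegative $\psi\in C_c^\infty(\R^3\setminus\{0\})$. Choose $\psi(su)=\chi(s)\eta(u)$ with $\chi\geq0$ and $\int s\chi(s)\dd s=1$. By homogeneity the left side equals $8\pi\int GL\eta\dd\sigma$, which is at least $8\pi\int hL\eta\dd\sigma$.
\hfill\qed

\section{Stability of the convex hull and of the volume}\label{sec:hull}

In this section $\Sigma$, and hence $\Omega$, is connected, and we scale so that $r(\Omega)=1$. Then $\mathrm dm\coloneqq|H|\dd A/(8\pi)$ is a probability measure on $\Sigma$. With $\omega\coloneqq(\operatorname{sign}H)\nu$, the identities \eqref{eq:virial} become
\begin{equation}\label{eq:m}
\int_\Sigma x\cdot\omega\dd m=1-\delta(\Omega)\qquad\text{and}\qquad\int_\Sigma\omega\dd m=0\,.
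\end{equation}

\subsection{An obstacle problem}
The next lemma provides the weights for Proposition \ref{prp:width}. The lower bound on $L\phi$ is a Lewy--Stampacchia inequality \cite{LS70}, whose standard proof we include.

\begin{lem}\label{lem:obstacle}
Let $\theta>0$. The functional $\|f\|^2+\theta\bar f^{\,2}$ has a minimizer $\phi$ among all $f\in H^1(\Sp)$ with $f\geq h$. With $\Lambda\coloneqq(1+\theta)\bar\phi$, it satisfies
\[
0\leq L\phi\leq\Lambda\,,\qquad\text{and}\qquad L\phi=\Lambda\quad\text{on }\{\phi>h\}\,.
\]
\end{lem}

\begin{proof}
Along a minimizing sequence, $f-f^{(1)}$ is bounded in $H^1$. So is $f^{(1)}$, because the nonnegative function $f-h$ has bounded integral. Hence a minimizer exists, and $\Lambda>0$ since $\bar h>0$. With $Q(f,g)\coloneqq\int(\frac12\nabla f\cdot\nabla g+fg)\dd\sigma$, minimality gives
\begin{equation}\label{eq:VI}
Q(\phi,f-\phi)\geq\int(2\phi-\Lambda)(f-\phi)\dd\sigma\qquad\text{for all }f\geq h\,.
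\end{equation}
In particular, $L\phi\leq\Lambda$.

Let $z$ minimize $\frac12Q(z,z)-\int2\phi z\dd\sigma$ under the constraint $z\leq\phi$. Then
\begin{equation}\label{eq:VI2}
Q(z,f-z)\geq\int2\phi(f-z)\dd\sigma\qquad\text{for all }f\leq\phi\,.
\end{equation}
Take $f=z+g$ with $g=(h-z)_+$. As $Lh\geq0$, we obtain $Q(z,g)\geq\int2hg\dd\sigma\geq Q(h,g)$. Thus $Q(g,g)\leq0$, that is, $z\geq h$.

We may now add \eqref{eq:VI} with $f=z$ to \eqref{eq:VI2} with $f=\phi$. This gives $Q(\phi-z,\phi-z)\leq0$, so $z=\phi$, and \eqref{eq:VI2} says that $L\phi\geq0$. Hence $\phi$ is continuous. On the open set $\{\phi>h\}$, variations of both signs are admissible in \eqref{eq:VI}, so $L\phi=\Lambda$ there.
\end{proof}

\subsection{Minkowski's inequality with remainder terms}

\begin{prp}\label{prp:master}
Let $\theta$, $\phi$, and $\Lambda$ be as in Lemma \ref{lem:obstacle}. If $\phi-\phi^{(1)}\leq\Lambda$, then
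\[
\delta(\Omega)\geq(1-\bar\phi)(1-\theta\bar\phi)+\|\phi\|^2+\int_\Sigma\big(\phi(\omega)-x\cdot\omega\big)\dd m\,.
\]
The hypothesis always holds for $\theta=1$.
\end{prp}

\begin{proof}
The function $\eta=\Lambda-\phi+\phi^{(1)}$ is nonnegative, and $L\eta=\Lambda-L\phi$ is nonnegative and vanishes where $\phi\neq h$. By \eqref{eq:m} and Proposition \ref{prp:width},
\begin{align*}
\Lambda-\int_\Sigma\phi(\omega)\dd m=\int_\Sigma\eta(\omega)\dd m&\geq\int hL\eta\dd\sigma\\
&=\int\phi(\Lambda-L\phi)\dd\sigma=\Lambda\bar\phi-\bar\phi^2+\|\phi\|^2\,.
\end{align*}
Together with the first identity in \eqref{eq:m}, this is the claim. The last assertion follows from Lemma \ref{lem:green}, (i).
\end{proof}

For $\theta=1$ all three remainder terms are nonnegative. This proves \eqref{eq:mink} for connected $\Sigma$, and the general case follows by summing over the components of $\Sigma$.

From now on, $\phi$ is a minimizer for $\theta=1$. Translating $\Omega$ adds the same linear function to $h$ and $\phi$, so we can arrange that $\phi^{(1)}=0$. Since $\delta(\Omega)<1$, we have $\bar\phi\leq2$. Therefore
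\begin{equation}\label{eq:crude}
h\leq\phi\leq4\qquad\text{and}\qquad\Sigma\subset\overline B_4\,,
\end{equation}
where balls without specified center are centered at the origin.

Until the end of Subsection \ref{sub:inner}, we let $\delta$ be any positive number with $\delta(\Omega)\leq\delta\leq\delta_0$, where $\delta_0$ is a sufficiently small universal constant. Proposition \ref{prp:master} then gives
\begin{equation}\label{eq:small}
(1-\bar\phi)^2+\|\phi\|^2+\int_\Sigma\big(h(\omega)-x\cdot\omega\big)\dd m\leq\delta\,.
\end{equation}

\subsection{Control of the convex hull}

\begin{prp}\label{prp:hull}
The support function satisfies
\[
\int|\nabla h|^2\dd\sigma\leq C\delta\,,\qquad1-C\delta\leq\bar h\leq1\,,\qquad\osc h\leq\sqrt{2\delta\log(1/\delta)}+C\sqrt\delta\,.
\]
\end{prp}

\begin{proof}
\emph{Step 1: The gradient.} Put $q\coloneqq\phi-h\geq0$, and let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nabla\phi|$. Let $u$ be a point of differentiability of $h$ with $\ell\coloneqq|\nabla h(u)|>0$. By \eqref{eq:contact} and \eqref{eq:crude}, we have $\ell\leq4$ and, for all $v\in\Sp$,
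\begin{equation}\label{eq:tangent}
h(v)\geq x(u)\cdot v\geq h(u)+\nabla h(u)\cdot v-2|v-u|^2\,.
\end{equation}
Let $D$ be the cap of radius $\ell/100$ around $u$. On a fixed proportion of $D$ we have $\nabla h(u)\cdot v\geq\ell^2/400$, and there \eqref{eq:tangent} gives $\phi(v)-\phi(u)\geq c\ell^2-q(u)$. On the other hand, the mean of $|\phi-\phi(u)|$ over $D$ is at most $C\ell\mathcal M(u)$, by the Poincar\'e inequality on dyadic caps. Hence $\ell^2\leq C(q(u)+\mathcal M(u)^2)$. The maximal theorem, \eqref{eq:norms}, and \eqref{eq:small} yield
\[
\int|\nabla h|^2\dd\sigma\leq C(\bar q+\delta)\,,\qquad\text{and so}\qquad\|q\|^2\leq C(\bar q+\delta)\,.
\]
Since $L\phi=2\bar\phi$ wherever $q>0$, we also have
\[
\bar\phi\,\bar q=\int q(L\phi-\bar\phi)\dd\sigma=-\langle q,\phi\rangle\leq C\sqrt{\delta(\bar q+\delta)}\,.
\]
It follows that $\bar q\leq C\delta$, which proves the first estimate.

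\emph{Step 2: The mean.} Proposition \ref{prp:width} with $\eta=1$ gives $\bar h\leq1$. So far we only know that $\bar h\geq1-C\sqrt\delta$. To improve this, let $\xi$ be a minimizer for $\theta=1/2$. Comparison with $\phi$ gives
\[
\|\xi\|^2+\tfrac12\bar\xi^{\,2}\leq\delta+\tfrac12\bar\phi^2\leq\tfrac12\bar h^2+C\delta\,.
\]
As $\bar\xi\geq\bar h$, we obtain $\|\xi\|^2\leq C\delta$ and $\bar\xi\leq\bar h+C\delta$. By Lemma \ref{lem:green}, (ii), the function $\xi-\xi^{(1)}$ is uniformly close to $\bar\xi$, and in particular it is at most $\frac32\bar\xi$. Proposition \ref{prp:master} thus applies and gives $(1-\bar\xi)(1-\bar\xi/2)\leq\delta$. Hence $\bar h\geq\bar\xi-C\delta\geq1-C\delta$.

\emph{Step 3: The oscillation.} Fix $v$ and average \eqref{eq:tangent} over all $u$ in the cap of radius $\rho=\delta^{1/4}$ around $v$. As $|\nabla h(u)\cdot v|\leq\rho|\nabla h(u)|$ there, Step 1 gives
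\[
h(v)\geq\min\phi-C\rho^{-2}\bar q-C\Big(\int|\nabla h|^2\dd\sigma\Big)^{\frac12}-2\rho^2\geq\min\phi-C\sqrt\delta\,.
\]
Since $h\leq\phi$, the last estimate follows from Lemma \ref{lem:green}, (ii), applied to $\phi$.
\end{proof}

In particular, we may assume that $3/4\leq h\leq5/4$.

\subsection{Control of the volume}
The domain $\Omega$ is contained in the star-shaped set $E\coloneqq\{tu\mid u\in\Sp,\ 0\leq t\leq h(u)\}$.

\begin{lem}\label{lem:volume}
We have $|\Omega|\geq\frac{4\pi}3(1-C\delta)$ and $|E\setminus\Omega|\leq C\delta$.
\end{lem}

\begin{proof}
For almost every $u$, the set $\Omega_2$ contains the ball $B_2(x(u))$. This ball contains $tu$ for all $t\geq0$ with
\[
t<h(u)+\sqrt{4-|\nabla h(u)|^2}\,,
\]
and the right side is at least $h(u)+2-|\nabla h(u)|^2/2$. Jensen's inequality and Proposition \ref{prp:hull} give $|\Omega_2|\geq\frac{4\pi}3(27-C\delta)$. On the other hand, $|\Sigma|\leq4\pi$ and $\int H_+\dd A\leq8\pi$, so Theorem \ref{thm:steiner} gives
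\[
|\Omega_2|\leq|\Omega|+\frac{4\pi}3(6+12+8)\,.
\]
This proves the first claim. The second follows because, by the Poincar\'e inequality,
\[
|E|=\frac{4\pi}3\int h^3\dd\sigma\leq\frac{4\pi}3\bar h^3+C\int(h-\bar h)^2\dd\sigma\leq\frac{4\pi}3+C\delta\,.\qedhere
\]
\end{proof}

\section{From the convex hull to the surface}\label{sec:shell}

\subsection{An inner ball}\label{sub:inner}
We keep the setting of Section \ref{sec:hull}. The last step of the next proof adapts the maximal function argument in Topping's diameter bound \cite{To08}.

\begin{prp}\label{prp:inner}
Every $x\in\Sigma$ satisfies $|x|\geq\min h-C\sqrt\delta$.
\end{prp}

\begin{proof}
Put $t_0\coloneqq\min h$, $t_1\coloneqq t_0-\sqrt\delta$, and $a(t)\coloneqq|\Sigma\cap B_t|$. The function $h(\omega)-x\cdot\omega$ is at least $(x\cdot\omega)_-$, and on $\Sigma\cap B_{t_1}$ it is at least $\sqrt\delta$. Hence \eqref{eq:small} implies
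\begin{equation}\label{eq:forces}
\int_\Sigma(H\,x\cdot\nu)_-\dd A\leq8\pi\delta\qquad\text{and}\qquad\int_{\Sigma\cap B_{t_1}}|H|\dd A\leq8\pi\sqrt\delta\,.
\end{equation}

\emph{Step 1: We have $a(t_1)\leq C\sqrt\delta$.} For almost every $t$, the set $\Omega\cup B_t$ has perimeter $|\Sigma|-a(t)+\mathcal H^2(\partial B_t\setminus\Omega)$. By the isoperimetric inequality and Lemma \ref{lem:volume}, this perimeter is at least $4\pi-C\delta$. Thus $a(t)\leq\mathcal H^2(\partial B_t\setminus\Omega)+C\delta$. As $B_{t_0}\subset E$, integration yields
\[
\sqrt\delta\,a(t_1)\leq\int_{t_1}^{t_0}a(t)\dd t\leq|E\setminus\Omega|+C\delta\leq C\delta\,.
\]

\emph{Step 2: There are universal $C_1,C_2$ such that $a(t_2)\leq C_1\delta$ for $t_2\coloneqq t_1-C_2\sqrt\delta$.} Let $t\in(1/2,t_1)$ be a regular value of $|x|$ on $\Sigma$, and put $\gamma_t\coloneqq\Sigma\cap\partial B_t$. The divergence theorem with \eqref{eq:forces} and the coarea formula give, respectively,
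\[
\int_{\gamma_t}|x^\top|\dd\mathcal H^1\leq2a(t)+8\pi\delta\qquad\text{and}\qquad a'(t)=\int_{\gamma_t}\frac t{|x^\top|}\dd\mathcal H^1\,.
\]
By the Cauchy--Schwarz inequality,
\[
\mathcal H^1(\gamma_t)^2\leq2a'(t)\big(2a(t)+8\pi\delta\big)\,.
\]
At the same time, \eqref{eq:MS} and \eqref{eq:forces} give $\mathcal H^1(\gamma_t)\geq c_0\sqrt{a(t)}-8\pi\sqrt\delta$. If $C_1$ is large, we conclude that $a'(t)\geq c$ whenever $a(t)\geq C_1\delta$. As $a$ is nondecreasing, $a(t_2)>C_1\delta$ would imply $a(t_1)\geq cC_2\sqrt\delta$. For large $C_2$ this contradicts Step 1.

\emph{Step 3: The surface $\Sigma$ does not meet $B_{t_2-2R}$ for $R\coloneqq C_3\sqrt\delta$ and a large universal $C_3$.} Suppose that it does. Let $\lambda$ be the image of the measure $|H|\dd A$ on $\Sigma\cap B_{t_2}$ under $x\mapsto|x|$, and put $c_1\coloneqq c_0/4$. The mass of $\lambda$ is at most $8\pi\sqrt\delta$. If $C_3$ is large, the weak type maximal inequality on $\R$ provides $s\in(t_2-2R,t_2-R)$ such that
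\[
\lambda([s-t,s+t])\leq c_1^2\,t\qquad\text{for all }t>0\,.
\]
Since $\Sigma$ is connected and not contained in $B_{t_0}$, there is $y\in\Sigma$ with $|y|=s$. By \eqref{eq:MS} and the coarea formula, $v(t)\coloneqq|\Sigma\cap B_t(y)|$ satisfies
\[
v'(t)\geq4c_1\sqrt{v(t)}-c_1^2\,t\qquad\text{for almost every }t\in(0,R)\,.
\]
For small $t$ we have $v(t)>c_1^2t^2$, because $v(t)/t^2\to\pi$. As long as $v(t)\geq c_1^2t^2$, we have $v'(t)\geq3c_1^2t$, so this bound persists up to $t=R$. Hence $c_1^2R^2\leq v(R)\leq a(t_2)\leq C_1\delta$, which is false for large $C_3$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:L1} and \ref{thm:shell} and of Proposition \ref{prp:deficits}}
We scale so that $r(\Omega)=1$. By \eqref{eq:mink} and the isoperimetric inequality, $|\Sigma|\leq4\pi$ and $|\Omega|\leq4\pi/3$. So $A_F$ and $A_\nu$ are universally bounded. By \eqref{eq:crude} the same is true of $W$ if $\Sigma$ is connected. We may therefore assume that $\delta(\Omega)$ is small.

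Suppose first that $\Sigma$ is connected, and let $\delta$ and the origin be as in Section \ref{sec:hull}. The volume bound is Lemma \ref{lem:volume}. Since $\max_\Sigma|x|=\max h$, Propositions \ref{prp:hull} and \ref{prp:inner} give
\[
W(\Omega)\leq\osc h+C\sqrt\delta\leq\sqrt{2\delta\log(1/\delta)}+C\sqrt\delta\,.
\]
Next, Proposition \ref{prp:hull} and Lemma \ref{lem:volume} give
\[
A_F(\Omega,0)\leq|E\setminus\Omega|+|E\,\Delta\,B_1|\leq C\delta+C\int|h-1|\dd\sigma\leq C\sqrt\delta\,.
\]
The ball $B_{1/2}$ does not meet $\Sigma$, so it lies in $\Omega$ by Lemma \ref{lem:volume}. Thus $|x|\geq1/2$ on $E\setminus\Omega$, and the divergence theorem yields
\begin{align*}
\tfrac12A_\nu(\Omega,0)^2=|\Sigma|-\int_\Omega\frac2{|x|}\dd x&\leq4\pi-\int_E\frac2{|x|}\dd x+C\delta\\
&=4\pi\Big(1-\int h^2\dd\sigma\Big)+C\delta\leq C\delta\,.
\end{align*}
Letting $\delta\downarrow\delta(\Omega)$ proves all estimates for connected $\Sigma$.

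In general, let $\Sigma_1,\dots,\Sigma_k$ be the components of $\Sigma$, and let $\Omega^j$ be the bounded region enclosed by $\Sigma_j$. The radii $r_j=r(\Omega^j)$ add up to $1$; let $r_1$ be the largest. With $\delta=\delta(\Omega)$, inequality \eqref{eq:mink} gives
\[
1-\delta=\frac1{4\pi}\sum_j|\Sigma_j|\leq\sum_jr_j^2\leq r_1\,.
\]
Hence $\sum_{j\geq2}r_j\leq\delta$. The surfaces $\Sigma_j$ with $j\geq2$ thus have total area at most $4\pi\delta^2$ and enclose a total volume of at most $C\delta^3$. It follows that $\delta(\Omega^1)\leq2\delta$, and the connected case applies to $\Omega^1$.

In particular, $\Omega^1$ is too large to lie inside another $\Omega^j$. So $\Omega$ and $\Omega^1$ have the same outer normal along $\Sigma_1$, and they agree outside $\bigcup_{j\geq2}\overline{\Omega^j}$. The bounds on $A_F$, $A_\nu$, and the volume therefore carry over from $\Omega^1$ to $\Omega$. The second assertion of Proposition \ref{prp:deficits} follows from the first and $|\Sigma|\leq4\pi$. Optimality is shown in the next subsection.
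\hfill\qed

\subsection{Sharpness of the exponents and of the constant}
Let $f$ be a smooth function on $\Sp$ with $\bar f=0$ and sufficiently small $C^2$-norm. Then $1+f$ is the support function of a convex domain $\Omega_f$ with positive curvature, and
\[
r(\Omega_f)=1\,,\qquad\delta(\Omega_f)=\|f\|^2\,.
\]

For Theorem \ref{thm:L1}, take $f=\tau P$ with a nonzero spherical harmonic $P$ of degree $2$, and let $\tau\downarrow0$. The deficit is of order $\tau^2$. Centers $y$ that stay away from the origin give asymmetries bounded from below. For small $y$, the radial function of $\Omega_f$ with respect to $y$ is $1+\tau P(u)-y\cdot u$, up to an error $O(\tau^2+|y|^2)$ in $C^1$. As $P$ is linearly independent of the affine functions, both $A_F(\Omega_f,y)$ and $A_\nu(\Omega_f,y)$ are at least a fixed multiple of $\tau$. So neither exponent can be lowered.

For Theorem \ref{thm:shell}, fix $u_\pm\in\Sp$ with $\alpha\coloneqq|u_+-u_-|\in(0,1)$, and put
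\[
f(u)\coloneqq\tau\log\frac{1+\varepsilon-u\cdot u_-}{1+\varepsilon-u\cdot u_+}\,,\qquad\tau\coloneqq c\,\varepsilon\,.
\]
Then $\bar f=0$ and $|\nabla^2f|\leq C\tau/\varepsilon$, so $f$ is admissible if $c$ and $\varepsilon$ are small. As $\varepsilon\to0$, the computation in the proof of Lemma \ref{lem:green} gives
\[
\delta\coloneqq\delta(\Omega_f)\leq\frac12\int|\nabla f|^2\dd\sigma=\tau^2\big(\log(1/\varepsilon)+O(1)\big)\,.
\]
Consequently,
\[
\sqrt{2\delta\log(1/\delta)}\leq(2+o(1))\,\tau\log(1/\varepsilon)\,.
\]
Both $\osc f$ and $f(u_+)-f(u_-)$ equal $2\tau(\log(1/\varepsilon)+O(1))$.

A shell around $\partial\Omega_f$ with center $y\notin\Omega_f$ has width at least $1$. For $y\in\Omega_f$, the smallest width is the oscillation of $u\mapsto f(u)-y\cdot u$. This oscillation is at least $2|y|-\osc f$, and it is also at least $f(u_+)-f(u_-)-\alpha|y|$. Using the first bound for $|y|>\osc f$ and the second otherwise, we find
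\[
W(\Omega_f)\geq(1-\alpha-o(1))\,2\tau\log(1/\varepsilon)\geq(1-\alpha-o(1))\sqrt{2\delta\log(1/\delta)}\,.
\]
Since $\alpha$ can be taken arbitrarily small, the constant $2$ is optimal.

\end{document}
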